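# Conformal and BMO stability of the $G_2$ Laplacian flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Laplacian flow of a closed $G_2$-structure converges to a torsion-free structure as soon as the conformal class of its metric is close to that of a torsion-free structure. Nothing is assumed about the conformal factor, the choice of 3-form for the given metric, or the cohomology class. Under an arbitrary bound on the conformal distortion, closeness in BMO suffices. For uniformly nondegenerate data, it follows that Bryant's stability expectation holds in $W^{s,p}$ when $sp\ge7$. We show that it fails when $sp<7$.

## 1. Introduction

Let $M$ be a closed connected 7-manifold. All $G_2$-structures are smooth unless stated otherwise. The Laplacian flow is
$$\partial_t\varphi=\Delta_\varphi\varphi,\qquad d\varphi=0,\qquad \varphi(0)=\varphi_0 .$$
Bryant [Br] expected that if $\bar\varphi$ is torsion-free and $\varphi_0\in[\bar\varphi]$ is near $\bar\varphi$ in an appropriate norm, then the flow converges to a point of $\mathrm{Diff}_0(M)\cdot\bar\varphi$.

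**Previous results.** Lotay and Wei [LW2] proved this for a norm involving at least nine derivatives; see also Xu and Ye [XY]. The best result we know is due to C. Li and Y. Li [LL], who require $\|\varphi_0-\bar\varphi\|_{C^0}$ to be small. It parallels the $L^\infty$ theory of Koch and Lamm [KL] for the Ricci–DeTurck flow. He and Yan [HY] proved a pseudolocality theorem, assuming a torsion bound along the flow.

**Notation.** Fix a metric $h$ on $M$. For a $G_2$-structure $\varphi$ with metric $g$, write
$$g=e^{2u}\hat g,\qquad \varphi=e^{3u}\hat\varphi,$$
where $\hat g$ has the same volume density as $h$. Thus $\hat g$ depends only on the conformal class of $g$. For $\Lambda\ge1$, let $\mathcal Q_\Lambda$ be the set of closed $G_2$-structures with $\Lambda^{-1}h\le\hat g\le\Lambda h$.

Using an isometric embedding $(M,h)\subset\mathbb R^n$, we regard tensors as vector-valued functions. Let $f_B$ be the mean of $f$ on an $h$-ball $B$, and put
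$$\operatorname{osc}(f,B)=(|f-f_B|)_B,\qquad [f]_r=\sup_{x\in M,\ s\le r}\operatorname{osc}(f,B(x,s)),$$
$$\|f\|_{\rm BMO}=\|f\|_{L^1}+\sup_r\,[f]_r .$$

**Theorem A.** *Let $h$ have nonnegative scalar curvature. For every $\Lambda$ there is $\varepsilon>0$ with the following property. If*
$$\varphi_0\in\mathcal Q_\Lambda\quad\text{and}\quad\|\hat g_0-h\|_{\rm BMO}\le\varepsilon,$$
*then the Laplacian flow from $\varphi_0$ exists for all time and converges exponentially in every $C^k$ to a torsion-free $G_2$-structure. If $h$ is the metric of a torsion-free structure $\bar\varphi$ and $[\varphi_0]=[\bar\varphi]$, then the limit lies in $\mathrm{Diff}_0(M)\cdot\bar\varphi$.*

**Corollary B.** *Let $\bar\varphi$ be torsion-free with metric $h$, and let $\varphi_0$ be a closed $G_2$-structure. The conclusions of Theorem A hold in each of the following cases.*

*(a) For some function $w$ we have $(1-\varepsilon)h\le e^{-2w}g_0\le(1+\varepsilon)h$, where $\varepsilon=\varepsilon(M,h)>0$.*

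*(b) We have $\Lambda^{-1}h\le g_0\le\Lambda h$, and $\varphi_0-\bar\varphi$ is sufficiently small, depending on $\Lambda$, in BMO or in a space $W^{s,p}$ with $sp\ge7$ and $1\le p<\infty$.*

Each part strictly contains the theorem of [LL]. Part (a) restricts only 27 of the 35 components of $\varphi_0$. Part (b) covers the critical spaces $W^{1,7}$ and $H^{7/2}$. It also covers data that no diffeomorphism brings $C^0$-close to $\bar\varphi$ (Section 7).

We also obtain a uniform existence time with no assumption on torsion or curvature.

**Theorem C.** *Given $\Lambda$ and $\delta>0$, there is $\varepsilon=\varepsilon(\Lambda,\delta)>0$ such that for every $(M,h)$ and $r_0>0$ there is $t_*>0$ with the following property. If $\varphi_0\in\mathcal Q_\Lambda$, $\mathrm{Vol}(g_0)=\mathrm{Vol}(h)$ and $[\hat g_0-h]_{r_0}\le\varepsilon$, then the flow exists on $[0,t_*]$ and $|\mathrm{Rm}|\le\delta/t$.*

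Finally, the Sobolev range in Corollary B(b) is optimal, and its metric bound cannot be dropped.

**Theorem D.** *On the flat torus $(\mathbb T^7,\phi)$ there are two sequences of torsion-free structures in $[\phi]$, none of which lies in $\mathrm{Diff}_0\cdot\phi$, with the following properties.*

*(a) The first converges to $\phi$ in every $W^{s,p}$ with $s\ge 0$ and $sp<7$, and its metrics are uniformly equivalent to $g_\phi$.*

*(b) The second converges to $\phi$ in $W^{1,7}$.*

These examples are stationary. They violate the conclusion of Bryant's expectation, but say nothing about singularity formation.

**Method.** We first show that a closed $G_2$-structure has small mean oscillation whenever its conformal class does. This is modelled on the stability theorems of John [J] and Reshetnyak [R] for almost isometric and almost conformal maps. We then use the divergence structure of the flow to show that the solution stays near local averages of its initial value.

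## 2. Preliminaries

### 2.1 Algebra and torsion

We use the conventions and standard facts of [Br, LW1]. The model forms are
$$\phi=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356},$$
$$*\phi=e^{4567}+e^{2367}+e^{2345}+e^{1357}-e^{1346}-e^{1256}-e^{1247}.$$
Let $\mathcal P$ be the $GL_7$-orbit of $\phi$, and let $g_E$ be the Euclidean metric. Each $\omega\in\mathcal P$ gives a splitting $\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$, where $\Lambda^3_1=\mathbb R\omega$ and $\Lambda^3_7=\{X\lrcorner *\omega\}$. The map $\omega\mapsto g_\omega$ is a proper submersion whose derivative has kernel $\Lambda^3_7$. Hence $W_\omega=\Lambda^3_1\oplus\Lambda^3_7$ is the tangent space at $\omega$ to the set of forms with metric conformal to $g_\omega$.

For a closed structure $\varphi$ with $\psi=*\varphi$, the torsion $T$ takes values in $\mathfrak g_2$, and
$$\nabla_X\varphi=TX\lrcorner\psi,\qquad \nabla_X\psi=-TX\wedge\varphi,\qquad \mathrm{Scal}_g=-|T|^2. \tag{1}$$
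The variation $\dot\varphi=\Delta_\varphi\varphi$ induces
$$\dot g=-2\,\mathrm{Ric}+T*T,\qquad (\mathrm{vol}_g)^{\cdot}=\tfrac23|T|^2\,\mathrm{vol}_g. \tag{2}$$

**Lemma 1.** *If $\xi\ne0$ is a covector, $\alpha\in W_\omega$ and $\xi\wedge\alpha=0$, then $\alpha=0$. Hence the constant coefficient operator $\square_\omega=\pi_{W_\omega}d^*_\omega d$ is strongly elliptic on $W_\omega$-valued functions.*

*Proof.* Since $G_2$ is transitive on orthonormal pairs, we may take $\omega=\phi$, $\xi=e^1$ and $\alpha=a\phi+(be_1+ce_2)\lrcorner *\phi$. The coefficients of $e^{246},e^{357},e^{345}$ in $\alpha$ are $a,b,c$, and they must vanish. ∎

### 2.2 The DeTurck flow

Let $D$ be the Levi-Civita connection of $h$, and let $V=\operatorname{tr}_g(\nabla-D)$ be the usual DeTurck vector field. For closed $\varphi$, consider
$$\partial_t\varphi=\Delta_\varphi\varphi+\mathcal L_V\varphi=d\big(A(\varphi)D\varphi\big),\qquad A(\varphi)D\varphi:=d^*_\varphi\varphi+V\lrcorner\varphi. \tag{3}$$
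Here $A(\omega)$ is a linear map depending smoothly and $GL_7$-equivariantly on $\omega\in\mathcal P$. In particular, $|A(\varphi)D\varphi|_g\le C|D\varphi|_g$.

If $\chi_t$ is the flow of $-V$, then $\chi_t^*\varphi(t)$ solves the Laplacian flow. Conversely, the harmonic map heat flow into $(M,h)$ converts a Laplacian flow into a solution of (3) for a short time [H, §6]. The Laplacian flow has a unique short-time solution for every closed initial structure [BX], so the same holds for (3).

The next lemma is the linearisation of Bryant and Xu, which we verify in this gauge.

**Lemma 2.** *If $\varphi_*$ is torsion-free with metric $h$ and $d\theta=0$, then $d(A(\varphi_*)D\theta)=-\Delta_h\theta$.*

*Proof.* The left side is the linearisation of (3) at $\varphi_*$. By (2), the metric variation it induces is the linearised Ricci–DeTurck operator applied to the metric variation of $\theta$. This operator is minus the Lichnerowicz Laplacian. The Lichnerowicz Laplacian commutes with parallel bundle maps and equals $\Delta_h$ on forms [SW].

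Therefore the exact form $Z=d(A(\varphi_*)D\theta)+\Delta_h\theta$ induces no metric variation, and $Z=X\lrcorner\psi_*$ for some vector field $X$. Now $\mathcal L_X\psi_*=dZ=0$, so $X$ is Killing. It is parallel by Bochner's theorem. Thus $Z$ is parallel and exact, hence zero. ∎

A closed form on $\mathbb R^7$ agrees locally with an exact form on a flat torus. So Lemma 2 gives $d(A(\omega)\partial\theta)=g_\omega^{ij}\partial_i\partial_j\theta$ for constant $\omega$ and closed $\theta$. Freezing coefficients at a point shows that, in coordinates, (3) reads
$$\partial_t\varphi-g^{ij}\partial_i\partial_j\varphi=A'(\varphi)*\partial\varphi*\partial\varphi+d\big(A(\varphi)\,\Gamma*\varphi\big), \tag{4}$$
where $\Gamma$ denotes the Christoffel symbols of $h$. The principal part is diagonal, so scalar interior $L^p$ and Schauder estimates apply to each component.

## 3. Closed structures in a fixed conformal class

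**Lemma 3.** *Let $\varphi$ be a Hölder continuous, weakly closed, positive 3-form whose metric is conformal to a smooth metric. Then $\varphi$ is smooth.*

*Proof.* Work in coordinates near a point $y_0$, and put $\omega=\varphi(y_0)$ and $\alpha=\pi_{W_\omega}\varphi$. By §2.1, near $y_0$ we have $\varphi=\alpha+G(y,\alpha)$, where $G$ is smooth and $\partial_\alpha G(y_0,\omega)=0$.

Denote difference quotients by a superscript $\tau$. Given $\mu>0$, on a small ball we have $|G(y,\alpha)^\tau|\le\mu|\alpha^\tau|+C$. For a cutoff $\zeta$ supported in this ball,
$$d(\zeta\alpha^\tau)=d\zeta\wedge\varphi^\tau-d(\zeta G^\tau).$$
Difference quotients of bounded functions are locally bounded in $H^{-1}$. Lemma 1 and Plancherel's theorem therefore give
$$\|\zeta\alpha^\tau\|_{L^2}\le C\|d(\zeta\alpha^\tau)\|_{H^{-1}}+C\|\zeta\alpha^\tau\|_{H^{-1}}\le C\mu\|\zeta\alpha^\tau\|_{L^2}+C_\zeta .$$
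Taking $\mu$ small shows that $\alpha\in H^1$ near $y_0$.

By the chain rule, $\square_\omega\alpha+\pi_{W_\omega}d_\omega^*d\,G(y,\alpha)=0$ is now a linear system for $\alpha$ in divergence form. It is a small perturbation of $\square_\omega$, and its coefficients and data are smooth functions of $(y,\alpha)$. Schauder theory [GM, Ch. 5] improves $C^{k,\gamma}$ to $C^{k+1,\gamma}$ for every $k\ge0$. ∎

Ball [Ba] classified conformally flat closed $G_2$-structures locally and showed that the complete ones are flat. We need a statement without completeness. The identities (6) below are equivalent to some of his structure equations.

**Proposition 4 (Liouville theorem).** *A closed $G_2$-structure on $\mathbb R^7$ with metric $g=e^{2u}g_E$ has constant coefficients.*

*Proof.* Define $\times$ by $\langle X\times Y,Z\rangle=\varphi(X,Y,Z)$. Let $X\wedge Y$ act on forms by $X\wedge(Y\lrcorner\,\cdot)-Y\wedge(X\lrcorner\,\cdot)$. Checking on $e_2,e_3$ gives $(X\wedge Y)\cdot\varphi=(X\times Y)\lrcorner\psi$.

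The curvature of $g$ is $R(X,Y)=PX\wedge Y+X\wedge PY$, where $P$ is the Schouten tensor. The Ricci identity for $\varphi$ and (1) give
$$(\nabla_XT)Y-(\nabla_YT)X=PX\times Y+X\times PY-TX\times TY .$$
Since $T$ is skew, the usual cyclic permutation argument solves for $\nabla T$:
$$2(\nabla_XT)(Y,Z)=2\varphi(PX,Y,Z)-\varphi(TX,TY,Z)-\varphi(TX,Y,TZ)+\varphi(X,TY,TZ).$$
As $T\in\mathfrak g_2$, we have $\varphi(TX,Y,Z)+\varphi(X,TY,Z)+\varphi(X,Y,TZ)=0$. Hence
$$2(\nabla_XT)(Y,Z)=\varphi\big((2P+T^2)X,Y,Z\big)+\varphi(X,TY,TZ), \tag{5}$$
and also
$$\varphi(T^2X,Y,Z)=\varphi(X,T^2Y,Z)+2\varphi(X,TY,TZ)+\varphi(X,Y,T^2Z).$$
Contract the last identity with $\varphi$, using $\varphi_{imk}\varphi_{ljk}=\delta_{il}\delta_{mj}-\delta_{ij}\delta_{ml}+\psi_{imlj}$. This gives
$$\varphi(e_i,Te_j,Te_k)\,\varphi_{ljk}=4(T^2)_{il}+|T|^2\delta_{il}.$$
Differentiating $T_{jk}\varphi_{ljk}=0$ and using $T_{jk}\psi_{jkml}=-2T_{ml}$ gives $\nabla_iT_{jk}\,\varphi_{ljk}=2(T^2)_{il}$. So contracting (5) with $\varphi$ yields $6(2P+T^2)+|T|^2\,\mathrm{Id}=0$. Therefore
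$$P=-\tfrac12T^2-\tfrac1{12}|T|^2\,\mathrm{Id},\qquad 2(\nabla_XT)(Y,Z)=\varphi(X,TY,TZ)-\tfrac16|T|^2\varphi(X,Y,Z). \tag{6}$$

Suppose $T_p\ne0$ at some point $p$. Since the dimension is odd, there is a maximal unit speed $g$-geodesic $c$ with $c(0)=p$ and $Tc'(0)=0$. By (6), the field $Y=Tc'$ satisfies the linear equation $2\langle Y',Z\rangle=\varphi(c',Y,TZ)$. Thus $Tc'\equiv0$, and $P(c',c')=-|T|^2/12$ along $c$.

Flatness of $e^{-2u}g$ gives $\nabla^2u=-P-du\otimes du+\frac12|du|^2g$. Hence $z(s)=e^{u(c(s))/2}$ satisfies
$$z''\ge\tfrac1{24}|T|^2z .$$
So $z$ is convex and nonconstant. After reversing and shifting the parameter, we have $z(s)\ge z(0)+bs$ for $s\ge0$, with $b>0$. The Euclidean length $\int z^{-2}\,ds$ of this half of $c$ is then finite, so it stays in a compact set. It is therefore defined for all $s\ge0$, and $z$ is bounded on it. This contradicts $b>0$.

Thus $T=0$. Now $\mathrm{Scal}_g=0$, so $e^{5u/2}$ is a positive harmonic function on $\mathbb R^7$. Hence $u$ is constant, and so is the parallel form $\varphi$. ∎

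## 4. The conformal class controls the form

Our theorems are unaffected by scaling $h$ by a constant. We may thus assume that the injectivity radius is at least $10$, that the embedding has second fundamental form of norm at most $1$, and that $\|h-g_E\|_{C^4(B_{10})}\le10^{-3}$ in all normal coordinates. Here $B_L$ denotes the Euclidean ball of radius $L$ about $0$. In Sections 4 and 5, constants depend only on $\Lambda$ unless indicated.

For $s\le r\le1$ and $B=B(x,r)$, the John–Nirenberg inequality [JN] and comparison of overlapping balls give
$$\big(e^{c|f-f_B|/[f]_r}\big)_B\le C,\qquad |f_{B(x',s)}-f_B|\le C\Big(1+\log\frac rs+\frac{d(x,x')}r\Big)[f]_r . \tag{7}$$
For $\varphi\in\mathcal Q_\Lambda$, put
$$N(r)=[(u,\hat\varphi)]_r,\qquad E(r)=[\hat g-h]_r .$$
Note that $[\hat g]_r\le E(r)+Cr$.

**Rescaled charts.** Given $x\in M$ and $r\le1$, identify $T_xM$ with $\mathbb R^7$. On $B_{1/r}$ define
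$$\iota(y)=\exp_x(ry),\qquad h'=r^{-2}\iota^*h,\qquad \check\varphi=r^{-3}\iota^*\hat\varphi,\qquad v=u\circ\iota-u_{B(x,r)} .$$
Then $|h'-g_E|+|\check\varphi-\hat\varphi\circ\iota|\le Cr|y|$, and $|\partial^kh'|\le Cr$ for $1\le k\le4$. The form $e^{3v}\check\varphi$ is closed. The values of $\check\varphi$ lie in the compact set
$$K=\{\omega\in\mathcal P:(4\Lambda)^{-1}g_E\le g_\omega\le4\Lambda g_E\},$$
and this remains true for $\varphi\in\mathcal Q_{2\Lambda}$.

By Chebyshev's inequality, there is a point of $B=B(x,r)$ at which $|\hat\varphi-\hat\varphi_B|\le3N(r)$ and $|\hat g-\hat g_B|\le3[\hat g]_r$. Let $\omega$ be the corresponding value of $\check\varphi$. Suppose $N(r)\le\eta_0$, where $\eta_0$ is small. Then (7) gives, for $1\le L\le1/r$,
$$\begin{gathered}\|e^{3|v|}\|_{L^4(B_L)}\le C_L,\qquad \|v\|_{L^8(B_L)}+\|\check\varphi-\omega\|_{L^8(B_L)}\le C_L(N(r)+r),\\ \|g_{\check\varphi}-g_\omega\|_{L^2(B_L)}\le C_L(E(r)+r).\end{gathered} \tag{8}$$
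If also $\mathrm{Vol}(g)=\mathrm{Vol}(h)$, then
$$|u_{B(x,r)}|\le a=a(M,h,r)\quad\text{for all }x. \tag{9}$$
Indeed, by (7) and Jensen's inequality, $(e^{7u})_B$ is comparable to $e^{7u_B}$, and the means $u_{B(x,r)}$ differ from each other by a bounded amount.

**Lemma 5.** *There are $\eta_0>0$ and $\gamma\in(0,1)$ such that, if $r\le1$ and $N(r)\le\eta_0$, then*
$$N(s)\le C(s/r)^\gamma+CE(r)\qquad(0<s\le r).$$

*Proof.* Use the rescaled chart at $(x,r)$ and the splitting defined by $\omega$. Write $N=N(r)$ and $E=E(r)$, and set
$$\alpha=3v\omega+\pi_7(\check\varphi-\omega),\qquad \beta=e^{3v}\check\varphi-\omega-\alpha .$$
Then $\alpha$ is $W_\omega$-valued and $d\alpha=-d\beta$. Taylor's formula on $K$ gives
$$|(1-\pi_7)(\check\varphi-\omega)|+|\beta|\le C|g_{\check\varphi}-g_\omega|+Ce^{3|v|}\big(v^2+|\check\varphi-\omega|^2\big).$$
By (8), the right side has $L^2(B_1)$ norm at most $C(N^2+E+r)$. Also $\|\alpha\|_{L^2(B_1)}\le C(N+r)$.

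Put $\alpha_1=-\square_\omega^{-1}\pi_{W_\omega}d_\omega^*d(\mathbf 1_{B_1}\beta)$. By Lemma 1 this is defined by a bounded Fourier multiplier, so $\|\alpha_1\|_{L^2}\le C\|\beta\|_{L^2(B_1)}$. Moreover $\square_\omega(\alpha-\alpha_1)=0$ in $B_1$, so
$$\sup_{B_{1/2}}|\partial(\alpha-\alpha_1)|\le C\big(\|\alpha\|_{L^2(B_1)}+\|\beta\|_{L^2(B_1)}\big).$$
The pair $(v,\check\varphi-\omega)$ is a linear function of $\alpha$, up to the error $(1-\pi_7)(\check\varphi-\omega)$ estimated above. Applying these bounds at all centres and all radii up to $r$, we get, for $\kappa\le1/4$,
$$N(\kappa r)\le C\kappa N+C\kappa^{-7/2}(N^2+E+r).$$
Choose first $\kappa$ and then $\eta_0$ so that $N(\kappa r)\le\frac12N(r)+C(E(r)+r)$. Since $N$ and $E$ are nondecreasing, we can iterate. This proves the lemma with $\kappa^\gamma=1/2$. ∎

We will use the following standard compactness fact.

$(*)$ *Suppose that $f_j$ is bounded in $L^1_{\rm loc}$, and that its mean oscillation on small balls of radius $s$ is at most $Cs^\gamma+o(1)$, locally uniformly as $j\to\infty$. Then a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a $C^\gamma$ function.*

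Indeed, the mollifications at scale $s$ are precompact, and they lie within $O(s^\gamma)+o(1)$ of $f_j$ in $L^1_{\rm loc}$. The limit is Hölder continuous by Campanato's theorem.

**Proposition 6.** *For every $\eta\in(0,\eta_0]$ there is $\varepsilon_1=\varepsilon_1(\Lambda,\eta)\in(0,1)$ such that, for $\varphi\in\mathcal Q_\Lambda$,*
$$r+E(r)\le\varepsilon_1\quad\Longrightarrow\quad N(r)\le\eta .$$

*Proof.* Otherwise there are $(M_j,h_j,\varphi_j,r_j)$ with $r_j+E_j(r_j)\to0$ and $N_j(r_j)>\eta$. Since $\varphi_j$ is smooth, its mean oscillation is continuous in the centre and radius, and tends to zero uniformly with the radius. After decreasing $r_j$, we therefore find points $x_j$ with
$$N_j(r_j)=\operatorname{osc}\big((u_j,\hat\varphi_j),B(x_j,r_j)\big)=\eta .$$

Pass to the rescaled charts at $(x_j,r_j)$. By (8), Lemma 5 and $(*)$, a subsequence of $(v_j,\check\varphi_j)$ converges in $L^1_{\rm loc}(\mathbb R^7)$ to a Hölder continuous pair $(v,\check\varphi)$, with $\check\varphi$ taking values in $K$. This pair has mean oscillation $\eta$ on $B_1$.

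By (8), the metric $g_{\check\varphi}$ is constant and $e^{3v_j}\check\varphi_j\to e^{3v}\check\varphi$ in $L^1_{\rm loc}$. So $e^{3v}\check\varphi$ is weakly closed, and its metric is conformal to a constant metric. It is smooth by Lemma 3 and constant by Proposition 4. Hence $v$ and $\check\varphi$ are constant, a contradiction. ∎

**Corollary 7.** *Suppose $\varphi_j\in\mathcal Q_\Lambda$, $\mathrm{Vol}(g_j)=\mathrm{Vol}(h)$ and $\|\hat g_j-h\|_{\rm BMO}\to0$. Then there is a smooth closed $G_2$-structure $\varphi_*$, with metric conformal to $h$, such that along a subsequence*
$$(\varphi_j,u_j,\hat\varphi_j)\to(\varphi_*,u_*,\hat\varphi_*)\quad\text{in }L^1.$$
*If $\mathrm{Scal}_h\ge0$, then $\varphi_*$ is torsion-free with metric $h$.*

Pindiprolu [P] proved compactness when the metrics themselves converge in $C^\infty$.

*Proof.* By Proposition 6, $N_j(r)\le\eta_0$ for a fixed small $r$ and all large $j$. By (9), Lemma 5 and $(*)$, the pairs $(u_j,\hat\varphi_j)$ subconverge to a Hölder continuous pair. By (7) and (9), $e^{12u_j}$ is bounded in $L^1$. So the forms $\varphi_j$ converge in $L^1$, and their volumes converge. The limit is smooth by Lemma 3.

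Put $w=e^{5u_*/2}$. Integrating the conformal change formula for scalar curvature and using (1) gives
$$\int\mathrm{Scal}_h\,w\,\mathrm{vol}_h=-\int|T_*|^2w^{9/5}\,\mathrm{vol}_h .$$
If $\mathrm{Scal}_h\ge0$, then $T_*=0$ and $\mathrm{Scal}_h=0$. Hence $w$ is harmonic, and the volume normalisation gives $w=1$. ∎

## 5. Uniform existence

For a solution of (3), define
$$\rho=\sqrt t\,e^{-u},\qquad q=e^{-3u}\big(\rho\,|D\varphi|_h+t\,|\partial_t\varphi|_h\big).$$
The length $\rho$ is the parabolic scale measured with $h$. It depends on the point, which lets us avoid any bound on the initial conformal factor.

**Proposition 8.** *There is $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let $\varphi_0\in\mathcal Q_\Lambda$ satisfy $\mathrm{Vol}(g_0)=\mathrm{Vol}(h)$ and $r+N(r)\le\delta^2$. Then the solution of (3) exists on $[0,t_*]$, where $t_*=t_*(M,h,r)>0$. For $0<t\le t_*$ it satisfies*
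$$\varphi(t)\in\mathcal Q_{2\Lambda},\qquad \rho\le r,\qquad q\le\delta, \tag{10}$$
$$\big|(u,\hat\varphi)(x,t)-(u_0,\hat\varphi_0)_{B(x,\rho(x,t))}\big|\le C\delta,\qquad |\mathrm{Rm}|_g\le C\delta/t. \tag{11}$$
*On each interval $[t_1,t_*]$ with $t_1>0$, the function $|u|$ and all derivatives of $\varphi$ are bounded in terms of $M,h,\Lambda,r,t_1$.*

*Proof.* Take $a$ from (9), and define $t_*$ by $e^{a+1}\sqrt{t_*}=r/8$. By smoothness, (10) holds for small $t$. Assume that it holds on $(0,t_0]$ for some $t_0\le t_*$, and fix $x_0\in M$. We prove (11), and strictly improve (10), at $(x_0,t_0)$.

*Step 1: rescaling.* Use the rescaled chart at $x_0$ with radius $\rho_0=\rho(x_0,t_0)\le\delta^2$. Put
$$\Phi(s)=t_0^{-3/2}\iota^*\varphi(t_0s),\qquad w(y,s)=u(\iota(y),t_0s)-u(x_0,t_0).$$
Then $\Phi=e^{3w}\check\varphi$ solves (3) for $0\le s\le1$ with background $h'$, and $w(0,1)=0$. The bound $q\le\delta$ gives
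$$|D\Phi|\le C\delta e^{4w}s^{-1/2},\qquad |\partial_s\Phi|\le C\delta e^{3w}s^{-1}.$$
It follows that $|\partial e^{-w}|\le C\delta s^{-1/2}$ and $|\partial_sw|\le C\delta/s$. Integrate first in space at $s=1$, and then in time. On $B_{c/\delta}\times(0,1]$ this gives $|w|\le1+C\delta\log(1/s)$.

For small $\delta_0$ we thus have $e^{4|w|}\le Cs^{-1/8}$ on this set, and so
$$|\partial\Phi|+|A(\Phi)D\Phi|\le C\delta s^{-5/8},\qquad |\partial_s\Phi|\le C\delta s^{-9/8}. \tag{12}$$
Integrating (3) in time, we obtain
$$\Phi(s)-\Phi(0)=d\sigma(s),\qquad |\sigma(s)|\le C\delta s^{3/8}. \tag{13}$$

*Step 2: comparison with the initial value.* Let $\omega_1=\Phi(0,1)\in K$ and $b=(u_0)_{B(x_0,\rho_0)}-u(x_0,t_0)$. Apply (8) to $\varphi_0$ at scale $\rho_0$. It gives a value $\omega_0$ of $\check\varphi_0$ on $B_1$ with
$$\|e^{-3b}\Phi(0)-\omega_0\|_{L^1(B_L)}\le C_L\delta^2\qquad(1\le L\le c/\delta). \tag{14}$$
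Integrate (13) at $s=1$ against a fixed bump function of integral one supported in $B_1$. By (12) and (14),
$$e^{3b}\big(\omega_0+O(\delta^2)\big)=\omega_1+O(\delta).$$
Since $\omega_0,\omega_1\in K$, the number $b$ is bounded. The Euclidean volume densities of $\omega_1$ and $\omega_0$ are $1$ and $1+O(\delta^2)$. Hence $b=O(\delta)$ and $\omega_1=\omega_0+O(\delta)$.

This proves the first estimate in (11). For small $\delta_0$ it also gives $(\frac32\Lambda)^{-1}h\le\hat g\le\frac32\Lambda h$ at $(x_0,t_0)$.

*Step 3: improvement of $q$.* Put $\Theta=(\Phi-\omega_1)/\delta$. Fix a cylinder $B_L\times[s_0,1]$ with $s_0>0$, and take $\delta$ small. By (12), $\Theta$ is uniformly bounded and Lipschitz there. The Christoffel symbols of $h'$ are $O(\delta^2)$ in $C^3$, so (4) gives
$$\partial_s\Theta-g_\Phi^{ij}\partial_i\partial_j\Theta=O(\delta).$$
Interior $L^p$ estimates bound $\partial\Theta$ in a parabolic Hölder norm on smaller cylinders. The right side is then bounded in that norm. Schauder estimates now bound $\partial^2\Theta$ and $\partial_s\Theta$ in the same norm, up to $s=1$. In particular $|\partial\Phi|+|\partial^2\Phi|\le C\delta$ at $(0,1)$, which proves the curvature estimate in (11).

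We claim that $q(x_0,t_0)\le\delta/2$ if $\delta_0=\delta_0(\Lambda)$ is small. Otherwise, take counterexamples with $\delta_j\to0$. A subsequence of $\Theta_j$ converges in $C^{2,1}_{\rm loc}(\mathbb R^7\times(0,1])$ to a solution $\Theta_\infty$ of a constant coefficient heat equation, with
$$|\partial\Theta_\infty|\le Cs^{-5/8},\qquad \big(|\partial\Theta_\infty|+|\partial_s\Theta_\infty|\big)(0,1)\ge\tfrac12 .$$

Let $\zeta\in C_c^\infty(\mathbb R^7)$, and integrate (13) against $\delta_j^{-1}\partial_i\zeta$. Constants contribute nothing, and by (14) the initial value contributes $O(\delta_j)$. In the limit,
$$\Big|\int\zeta\,\partial_i\Theta_\infty(s)\Big|\le Cs^{3/8}\|\partial^2\zeta\|_{L^1}.$$
Since $\partial_i\Theta_\infty(s)$ is bounded, this extends to Schwartz functions $\zeta$. A bounded solution of the heat equation is given by convolution with the heat kernel. Taking $\zeta$ to be this kernel gives
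$$|\partial_i\Theta_\infty(s')|\le \frac{Cs^{3/8}}{s'-s}\qquad(0<s<s'\le1).$$
Letting $s\to0$ gives $\partial\Theta_\infty=0$, and then $\partial_s\Theta_\infty=0$. This contradiction proves the claim.

*Step 4: improvement of $\rho$.* By (11), (7) and (9),
$$|u(x_0,t_0)|\le a+1+\tfrac12\log(r/\rho_0).$$
Since $e^{u(x_0,t_0)}=\sqrt{t_0}/\rho_0$, this says that
$$(\rho_0/r)^{3/2}\le e^{a+1}\sqrt{t_0}/r,\qquad (\rho_0/r)^{1/2}\ge e^{-a-1}\sqrt{t_0}/r. \tag{15}$$
The first inequality gives $\rho_0\le r/4$.

By continuity, (10), (11) and (15) hold as long as the solution exists and $t\le t_*$. Away from $t=0$, (15) bounds $|u|$ and $1/\rho$. So $\varphi$ stays in a compact set of positive forms and has bounded first derivatives. Interior estimates for (4) bound all higher derivatives. The solution therefore extends to $[0,t_*]$ with the stated bounds. ∎

**Proof of Theorem C.** Choose $\delta'\le\delta_0$ with $C\delta'\le\delta$ and $\eta:=\delta'^2/2\le\eta_0$. Put $\varepsilon=\varepsilon_1(\Lambda,\eta)/2$ and $r=\min(r_0,\eta,\varepsilon)$. Proposition 6 gives $r+N(r)\le\delta'^2$. Apply Proposition 8 with $\delta'$, and pull back by $\chi_t$. ∎

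## 6. Convergence

**Proof of Theorem A.** It suffices to show that every sequence $\varphi_j\in\mathcal Q_\Lambda$ with $\|\hat g_j-h\|_{\rm BMO}\to0$ has a subsequence for which the conclusions hold. Scale each $\varphi_j$ by a constant so that $\mathrm{Vol}(g_j)=\mathrm{Vol}(h)$. In the cohomologous case we then have $[\varphi_j]=\lambda_j[\bar\varphi]$ with $\lambda_j>0$.

By Corollary 7, we may assume that $\varphi_j\to\varphi_*$ in $L^1$, where $\varphi_*$ is torsion-free with metric $h$. By Propositions 6 and 8, the solutions $\varphi_j(t)$ of (3) exist on a common interval $[0,t_*]$. A subsequence converges smoothly on compact subsets of $M\times(0,t_*]$ to a solution $\varphi_\infty(t)$.

For any solution of (3), Lemma 2 shows that $\theta=\varphi-\varphi_*$ satisfies
$$\partial_t\theta=-\Delta_h\theta+dF,\qquad F=\big(A(\varphi)-A(\varphi_*)\big)D\theta. \tag{16}$$
For exact 3-forms $\xi$, Hodge theory gives $\|\xi\|_{H^1}\le C\|d^*\xi\|_{L^2}$. So there is $\mu>0$ such that, for exact $\xi$ and any 2-form $G$,
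$$|G|\le\mu(|\xi|+|D\xi|)\quad\Longrightarrow\quad\langle-\Delta_h\xi+dG,\xi\rangle_{L^2}\le-\mu\|\xi\|_{L^2}^2. \tag{17}$$

*Step 1: $\varphi_\infty(t)=\varphi_*$ for small $t$.* Fix a small $\delta$. By Proposition 6, Proposition 8 applies with this $\delta$ and a fixed $r\le\delta^2$ for all large $j$. We pass to the limit in (11), using the $L^1$ convergence of the initial data and the smoothness of $\varphi_*$. This gives
$$\limsup_{t\to0}\|\varphi_\infty(t)-\varphi_*\|_{C^0}\le C\delta.$$
As $\delta$ is arbitrary, $\theta_\infty=\varphi_\infty-\varphi_*$ tends uniformly to zero as $t\to0$.

The smooth form $\theta_\infty(t)$ is exact, since it is the $L^1$ limit of the exact forms $\varphi_j(t)-\varphi_j(0)$. By (16) and (17), $\|\theta_\infty\|_{L^2}$ is nonincreasing on some interval $(0,t_1]$. Hence it vanishes there. Consequently $\theta_j=\varphi_j(t)-\varphi_*$ tends to zero smoothly on $M\times[t_1/2,t_1]$.

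*Step 2: long-time existence.* Fix a small $\mu'>0$. For large $j$, let $[t_1,t_2)$ be the maximal interval on which the solution exists and $\|\theta_j\|_{C^1}<\mu'$. There the leading coefficients in (4) are uniformly close to those of $h$, and the right side is bounded. Interior $L^p$ and Schauder estimates bound all derivatives of $\theta_j$ on $[t_1,t_2)$, independently of $j$.

The exact form $\xi=\partial_t\theta_j$ satisfies
$$\partial_t\xi=-\Delta_h\xi+d(\partial_tF),\qquad |\partial_tF|\le C\mu'(|\xi|+|D\xi|).$$
By (17), $\|\xi(t)\|_{L^2}\le e^{-\mu(t-t_1)}\|\xi(t_1)\|_{L^2}$. Hence
$$\sup_{[t_1,t_2)}\|\theta_j\|_{L^2}\le\|\theta_j(t_1)\|_{L^2}+\mu^{-1}\|\partial_t\theta_j(t_1)\|_{L^2}\longrightarrow0 .$$
By interpolation, $\|\theta_j\|_{C^1}\le\mu'/2$ on $[t_1,t_2)$ for large $j$. Thus $t_2=\infty$. Interpolation also shows that $\varphi_j(t)$ converges exponentially in every $C^k$ to a stationary solution $\tilde\varphi$ of (3). Its volume is constant in time, so $\tilde\varphi$ is torsion-free by (2).

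*Step 3: removing the gauge.* The field $V=V(\tilde\varphi)$ preserves $\tilde\varphi$, so it is parallel for the Ricci-flat metric $\tilde g$. Let $V^\flat$ be its $\tilde g$-dual. Since $h$ is also Ricci-flat, the class of $V^\flat$ has a $D$-parallel representative $\nu=V^\flat+df$. By the definition of $V$, we have $\operatorname{div}_{\tilde g}\nu=-\nu(V)$. Integrating gives
$$0=\int\big(|V|^2+V(f)\big)\,\mathrm{vol}_{\tilde g}=\int|V|^2\,\mathrm{vol}_{\tilde g}.$$
So $V(\varphi_j(t))$ decays exponentially in every $C^k$. By Gronwall's inequality, $\chi_t$ converges exponentially in every $C^k$ to some $\chi_\infty\in\mathrm{Diff}_0(M)$. The Laplacian flow $\chi_t^*\varphi_j(t)$ then converges in the same sense to $\chi_\infty^*\tilde\varphi$.

*Step 4: the cohomologous case.* The form $\xi=\tilde\varphi-\lambda_j\bar\varphi$ is exact, and $D\xi=D\tilde\varphi$. Stationarity and Lemma 2 give
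$$0=-\Delta_h\xi+d\big((A(\tilde\varphi)-A(\varphi_*))D\xi\big).$$
By (17), $\xi=0$. After undoing the scaling, the limit of the Laplacian flow is $\chi_\infty^*\bar\varphi$. ∎

**Proof of Corollary B.** In case (a), $|\hat g_0-h|\le C\varepsilon$, so Theorem A applies with $\Lambda=2$.

In case (b), $W^{s,p}$ embeds in BMO, so we may assume $\|\varphi_0-\bar\varphi\|_{\rm BMO}\le\varepsilon$. We have $\varphi_0\in\mathcal Q_{\Lambda^2}$, and $\hat g_0(x)$ is a uniformly Lipschitz function of $(x,\varphi_0(x))$. Hence
$$\|\hat g_0-h\|_{L^1}\le C\varepsilon,\qquad [\hat g_0-h]_r\le C(\varepsilon+r).$$
On balls of radius at least $r$, the mean oscillation is at most $C\varepsilon r^{-7}$. Taking $r=\varepsilon^{1/8}$ gives $\|\hat g_0-h\|_{\rm BMO}\le C\varepsilon^{1/8}$, and Theorem A applies. ∎

## 7. Examples and sharpness

Let $\mathbb T^7=\mathbb R^7/\mathbb Z^7$.

**Data far from every $C^0$-small perturbation.** Fix a large $m$. Points have zero 3-capacity in dimension three. So there are smooth functions $b(y_1,y_2,y_3)$ with $0\le b\le m=b(0)$ and arbitrarily small $W^{1,3}(\mathbb T^3)$ norm, and hence arbitrarily small BMO norm. Put
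$$w=1+b-\int b,\qquad \varphi_0=\phi+(w-1)e^{123}.$$
Then $\varphi_0\in[\phi]$, and its metric is
$$w^{2/3}(dy_1^2+dy_2^2+dy_3^2)+w^{-1/3}(dy_4^2+\dots+dy_7^2).$$
Corollary B(b), with $\Lambda=2m$, applies to $\varphi_0$ and to all its sufficiently small closed perturbations. This metric has a noncontractible loop of length at most $m^{-1/6}$. Every such loop in the flat torus has length at least $1$. So no pullback of $\varphi_0$ by a diffeomorphism is $C^0$-close to $\phi$.

**Proof of Theorem D.** Farrell and Ontaneda [FO] used exotic differential topology to obstruct convergence statements for the Ricci flow. We use two classical facts.

1. There is an exotic 8-sphere $\Sigma$ [KM]. By the h-cobordism theorem, it is obtained by gluing two discs along a diffeomorphism of $S^7$. We may take this to be a diffeomorphism $f$ supported in a ball $B_1\subset\mathbb R^7$.
2. The manifold $\mathbb T^8\#\Sigma$ is not diffeomorphic to $\mathbb T^8$. See [W, §15A], or the section on exotic tori in [CFZ].

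For $r<1/4$, regard $f_r(y)=rf(y/r)$ as a diffeomorphism of $\mathbb T^7$. It is homotopic to the identity. It is not smoothly isotopic to the identity, since its mapping torus is $\mathbb T^8\#\Sigma$.

Let $F$ be any diffeomorphism isotopic to $f_r$. Then $F^*\phi$ is torsion-free and lies in $[\phi]$. Suppose that $F^*\phi=\chi^*\phi$ with $\chi\in\mathrm{Diff}_0$. Then $F\circ\chi^{-1}$ is an isometry homotopic to the identity, hence a translation. This would put $F$ in $\mathrm{Diff}_0$. Thus $F^*\phi\notin\mathrm{Diff}_0\cdot\phi$.

(a) The coefficients of $f_r^*\phi-\phi$ are fixed compactly supported functions of $y/r$. So the metrics are uniformly equivalent to $g_\phi$, and
$$\|f_r^*\phi-\phi\|_{W^{s,p}}\le Cr^{7/p-s}.$$
This tends to zero with $r$ when $sp<7$.

(b) Given $\lambda\in(0,1)$, choose a smooth nondecreasing function $\ell$ equal to $\lambda$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For large $L$, put
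$$S(y)=\ell(L^{-1}\log|y|)\,y .$$
This defines a diffeomorphism of $\mathbb T^7$, isotopic to the identity by linear interpolation. It equals the identity for $|y|\ge e^{-L}$ and $\lambda y$ for $|y|\le e^{-2L}$. In between, $|\partial S|\le C$ and $|\partial^2S|\le C/(L|y|)$. Therefore
$$\|S^*\phi-\phi\|_{W^{1,7}}^7\le C(e^{-7L}+L^{-6}).$$
For $r<e^{-2L}$ we have
$$(S\circ f_r)^*\phi=S^*\phi+\lambda^3(f_r^*\phi-\phi).$$
The last term has $W^{1,7}$ norm at most $C\lambda^3$. Choosing $\lambda$ small and then $L$ large makes $(S\circ f_r)^*\phi$ arbitrarily close to $\phi$ in $W^{1,7}$. ∎

## References

[Ba] G. Ball, *Closed $G_2$-structures with conformally flat metric*, arXiv:2002.01634.

[Br] R. Bryant, *Some remarks on $G_2$-structures*, Proc. Gökova Geometry-Topology Conference 2005, 75–109.

[BX] R. Bryant, F. Xu, *Laplacian flow for closed $G_2$-structures: short time behavior*, arXiv:1101.2004.

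[CFZ] S. Cecchini, G. Frenck, R. Zeidler, *Positive scalar curvature with point singularities*, arXiv:2407.20163.

[FO] F. T. Farrell, P. Ontaneda, *A caveat on the convergence of the Ricci flow for pinched negatively curved manifolds*, Asian J. Math. 9 (2005).

[GM] M. Giaquinta, L. Martinazzi, *An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs*, 2nd ed., Edizioni della Normale, 2012.

[H] R. Hamilton, *The formation of singularities in the Ricci flow*, Surveys in Differential Geometry II (1995), 7–136.

[HY] W. He, L. Yan, *Pseudolocality of $G_2$-Laplacian flow*, arXiv:2610.38408.

[J] F. John, *Rotation and strain*, Comm. Pure Appl. Math. 14 (1961), 391–413.

[JN] F. John, L. Nirenberg, *On functions of bounded mean oscillation*, Comm. Pure Appl. Math. 14 (1961), 415–426.

[KL] H. Koch, T. Lamm, *Geometric flows with rough initial data*, Asian J. Math. 16 (2012), 209–235.

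[KM] M. Kervaire, J. Milnor, *Groups of homotopy spheres I*, Ann. of Math. 77 (1963), 504–537.

[LL] C. Li, Y. Li, *$C^0$ stability of torsion-free $G_2$ structures along the Laplacian flow*, arXiv:2611.26144.

[LW1] J. Lotay, Y. Wei, *Laplacian flow for closed $G_2$ structures: Shi-type estimates, uniqueness and compactness*, Geom. Funct. Anal. 27 (2017), 165–233.

[LW2] J. Lotay, Y. Wei, *Stability of torsion-free $G_2$ structures along the Laplacian flow*, J. Differential Geom. 111 (2019), 495–526.

[P] S. T. Pindiprolu, *Closed $G_2$-structures with fixed metric: compactness and almost-abelian fibres*, arXiv:2611.26292.

[R] Yu. G. Reshetnyak, *Stability Theorems in Geometry and Analysis*, Kluwer, 1994.

[SW] U. Semmelmann, G. Weingart, *The standard Laplace operator*, Manuscripta Math. 158 (2019), 273–293.

[W] C. T. C. Wall, *Surgery on Compact Manifolds*, 2nd ed., Amer. Math. Soc., 1999.

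[XY] F. Xu, R. Ye, *Existence, convergence and limit map of the Laplacian flow*, arXiv:0912.0074.
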